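\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=32mm, vmargin=27mm, includefoot]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vareps}{\varepsilon}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{Higher rank without rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in every dimension at least five, irreducible non-symmetric Hadamard manifolds in which every
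geodesic lies in a flat of dimension at least two. Thus the Higher Rank Rigidity Theorem is false without a
hypothesis on the isometry group. The examples may be chosen to have uniformly negative Ricci curvature, or to
cover a manifold of quadratic volume growth which is flat outside a compact set. Their Tits boundaries have
diameter $\pi$ and are neither joins nor buildings.
\end{abstract}

\maketitle

\section{Introduction}

The structure theory of non-positively curved spaces relies on two kinds of finiteness assumptions. The first
concerns the space, which is usually taken to be locally compact. P.-E.~Caprace and A.~Lytchak \cite{CL} showed
that, for a number of basic results, this may be traded for a bound on the dimension. The second concerns the
isometry group, which is asked to be large enough to make geodesics recur. The purpose of this paper is to show
that the central theorem of the subject cannot be freed from an assumption of the second kind, even for smooth
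manifolds.

A \textbf{Hadamard manifold} is a complete simply connected Riemannian manifold of non-positive sectional
curvature. A \textbf{$k$-flat} is a totally geodesic submanifold isometric to $\RR^k$. The \textbf{rank} of a
Hadamard manifold is the largest $k$ such that every geodesic is contained in a $k$-flat. Riemannian products
have rank at least two, and so do most symmetric spaces of non-compact type.

The Higher Rank Rigidity Theorem of W.~Ballmann \cite{Ballmann} and K.~Burns--R.~Spatzier \cite{BS} asserts that
there are no other examples, provided the curvature is bounded and there is a quotient of finite volume.
P.~Eberlein and J.~Heber \cite{EH} reached the same conclusion assuming only the \textbf{duality condition}: for
each geodesic $c$ there are isometries $g_i$ with $g_i x \to c(+\infty)$ and $g_i^{-1}x \to c(-\infty)$, where
$x$ is a base point.

The hypothesis on the rank and the conclusion are both independent of any group, and one is led to ask whether
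the group is needed at all. The conclusion is known to hold for homogeneous Hadamard manifolds, by Heber
\cite{Heber}, and in dimension three, by R.~Bettiol and B.~Schmidt \cite{BetS}. Counterexamples are known if one
changes the sign of the curvature \cite{SS} or gives up completeness \cite{BerS}. To our knowledge, the question
has remained open for general Hadamard manifolds. The answer is negative.

\begin{thm}\label{main}
Let $k \geq 2$ and $n \geq k+3$ be integers. There is a smooth $n$-dimensional Hadamard manifold of bounded
curvature whose rank is $k$ and whose holonomy group is $\SO(n)$.

In particular, in every dimension $n\geq 5$ there is a Hadamard manifold of rank at least two which is neither a
Riemannian product nor a symmetric space.
\end{thm}

\begin{rem}
The rank is often defined as the least dimension of the space of parallel Jacobi fields along a geodesic. The two
definitions give the same number for all our examples, see Proposition~\ref{rank}.
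\end{rem}

The construction is elementary. We start with a product $B \times F_1 \times \dots \times F_m$ and warp each
factor $F_j$ by a convex function on $B$, in the manner of R.~Bishop and B.~O'Neill \cite{BO}. The result is made
of pieces carrying different local product structures, as are the graph manifolds of M.~Gromov \cite{Gromov}. The
key point is that the $m$ warpings take place over disjoint regions, each of which has a convex complement. A
geodesic has only two ends, so that it visits at most two of these regions. Hence every single geodesic sees
$m-2$ direct factors, whereas the holonomy group sees none.

Some gap between the rank and the dimension is unavoidable.

\begin{thm}\label{corankone}
Let $M$ be a Hadamard manifold of dimension $n \geq 3$ and rank at least $n-1$. Then $M$ is the Riemannian
product of $\RR^{n-2}$ and a surface.
\end{thm}

For $n=3$ this is contained in \cite{BetS}. Theorems~\ref{main} and~\ref{corankone} decide whether rigidity holds
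in dimension $n$ and rank $k\geq 2$ for all pairs $(n,k)$ with $k \neq n-2$.

\medskip
The construction is flexible enough to rule out several natural substitutes for the duality condition. We now
describe three of them.

\subsection*{Quotients of slow growth}

The finiteness of the volume cannot be weakened to a quadratic bound on its growth, even for manifolds of finite
topological type whose ends are flat.

\begin{thm}\label{growth}
For each $n \geq 5$ there is a complete $n$-dimensional Riemannian manifold $N$ of non-positive curvature with
the following properties.
\begin{enumerate}
\item $N$ is diffeomorphic to the product of a torus and a sphere with finitely many punctures.
\item $N$ is flat outside a compact set, and has positive injectivity radius and quadratic volume growth.
\item The universal cover of $N$ has rank $n-3$ and holonomy group $\SO(n)$.
\end{enumerate}
\end{thm}

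\subsection*{Negative Ricci curvature}

The preceding examples split off Euclidean factors locally, and one might suspect that this is responsible for
the lack of rigidity. It is not. We denote by $\HH^d$ the real hyperbolic space of dimension $d$.

\begin{thm}\label{ricci}
Let $m \geq 3$ and $d, e_1, \dots, e_m \geq 2$. The symmetric metric $g_0$ on
$$\HH^d \times \HH^{e_1} \times \dots \times \HH^{e_m}$$
belongs to a smooth family of metrics $(g_\vareps)_{\vareps \geq 0}$ such that, for each $\vareps>0$, the metric
$g_\vareps$ is a Hadamard metric of rank $m-1$ with full holonomy group, bounded sectional curvature, and Ricci
curvature bounded above by a negative constant.
\end{thm}

\subsection*{Periodic flats and the Tits boundary}

A flat is called \textbf{periodic} if some group of isometries of the ambient space preserves it and acts on it
properly and cocompactly. S.~Stadler \cite[Theorem~A]{StI} has proved a rigidity theorem which requires no global
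recurrence. It applies to a locally compact CAT(0) space whose Tits boundary has dimension $k-1 \geq 1$, in which
every geodesic lies in a $k$-flat, and which contains a periodic $k$-flat. Such a space is a symmetric space, a
Euclidean building or a product. The assumption on the dimension of the boundary cannot be removed.

\begin{cor}\label{tits}
For each $k \geq 2$ there is a Hadamard manifold of rank $k$ which contains a periodic $k$-flat, and whose Tits
boundary has diameter $\pi$ but is neither a spherical join nor a spherical building.
\end{cor}

\subsection*{What is not proved}

Our examples do not bear on Ballmann's conjecture for CAT(0) spaces with a proper cocompact group action, for
which we refer to \cite{StII}. We also leave open the case of rank $n-2$, which includes dimension four, and the
case of real-analytic metrics. Finally, the fundamental group in Theorem~\ref{growth} preserves a proper convex
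subset of the universal cover, and that subset is a product. We do not know whether rigidity holds when the
isometry group acts minimally and without fixed point at infinity, which is the setting of \cite{CM} and
\cite{CL}.

\section{Preliminaries}

\subsection{Flats and parallel Jacobi fields}\label{sec:flats}
All manifolds and functions are smooth. Our sign convention is that a space of constant curvature $\kappa$ has
$R(u,v) = \kappa\, u \wedge v$, where $u \wedge v$ denotes the skew-symmetric map
$$z \longmapsto \la v,z\ra u - \la u,z\ra v .$$

A parallel field $w$ along a non-constant geodesic $c$ is a Jacobi field if and only if $R(w,c')c'=0$. We say
that $c$ has \textbf{rank one} if the constant multiples of $c'$ are the only such fields. This is the case, for
instance, if $c$ passes through a point at which all sectional curvatures are negative. A $k$-flat containing $c$
provides $k$ linearly independent parallel Jacobi fields along $c$.

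By the Arzel\`a--Ascoli theorem, a sequence of $k$-flats meeting a fixed compact subset of a Hadamard manifold
sub-converges to a $k$-flat. Hence the set of unit vectors tangent to some $k$-flat is closed.

\subsection{Warped products}\label{sec:warped}
We recall some formulas from \cite[\S7]{BO}; see also \cite[Chapter~7]{ON}. Let $B$ and $F$ be Riemannian
manifolds and let $f$ be a positive function on $B$. The \textbf{warped product} $B \times_f F$ is the manifold
$B \times F$ with the metric $g_B + f^2 g_F$. Vectors tangent to $B$ are called \textbf{horizontal} and denoted
by $Y, Y'$. Vectors tangent to $F$ are called \textbf{vertical} and denoted by $X,X'$. Unless otherwise
indicated, norms refer to the warped metric.

Each slice $B \times \{y\}$ is totally geodesic. For $X \in T_yF$, the field $X/f$ is parallel along that slice.
We have
\begin{equation}\label{eq:mixed}
R(Y,X) = -\frac1f\, (\nabla_Y \nabla f) \wedge X,
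\qquad\text{whence}\qquad
R(X,Y)Y = -\frac{\Hess f(Y,Y)}{f}\, X .
\end{equation}
For $v = Y+X$ and $w = Y'+X'$ we have
\begin{equation}\label{eq:sec}
\begin{split}
\la R(v,w)w,v\ra ={}& \la R_B(Y,Y')Y',Y\ra\\
&+ \frac{K_F(X,X') - |\nabla f|^2}{f^2}\,\big(|X|^2|X'|^2 - \la X,X'\ra^2\big)\\
&- \frac1f \Big( |X'|^2 \Hess f(Y,Y) + |X|^2 \Hess f(Y',Y')\\
&\qquad\qquad - 2\la X,X'\ra \Hess f(Y,Y') \Big),
\end{split}
\end{equation}
where $K_F$ is the sectional curvature of $F$. If $f$ is convex, the last bracket is non-negative by the
Cauchy--Schwarz inequality. Thus $B\times_f F$ is non-positively curved as soon as $B$ and $F$ are non-positively
curved and $f$ is convex.

Finally, if $F = \HH^e$, then $\Ric(Y,X)=0$ and
\begin{equation}\label{eq:ric}
\begin{split}
\Ric(Y,Y) &= \Ric_B(Y,Y) - \frac{e}{f} \Hess f(Y,Y),\\
\Ric(X,X) &= -\Big( \frac{\Delta f}{f} + (e-1)\, \frac{1 + |\nabla f|^2}{f^2} \Big) |X|^2 ,
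\end{split}
\end{equation}
where $\Delta f$ is the trace of $\Hess f$.

\section{Warping over disjoint regions}\label{sec:construction}

\subsection{The construction}\label{sec:setup}
Throughout this section we fix an integer $m \geq 3$ and the following data.
\begin{itemize}
\item Hadamard manifolds $(B,g_B)$ and $(F_1,g_1), \dots, (F_m,g_m)$ of positive dimension.
\item Convex functions $f_1, \dots, f_m : B \to [1,\infty)$ such that the open sets $U_j = \{f_j > 1\}$ are
non-empty and have pairwise disjoint closures.
\end{itemize}
We endow $M = B \times F_1 \times \dots \times F_m$ with the metric
$$g = g_B + \sum_{j=1}^m f_j^2\, g_j ,$$
and we write $n = \dim M$. The components of a curve $c$ in $M$ are denoted by $c_0, c_1, \dots, c_m$, where
$c_0$ takes values in $B$.

Near any point of $B$, all but at most one of the functions $f_j$ are equal to $1$. Hence $M$ is locally the
Riemannian product of some $B \times_{f_j} F_j$ with the remaining factors, and the formulas of
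\S\ref{sec:warped} apply.

\begin{lem}\label{hadamard}
$M$ is a Hadamard manifold.
\end{lem}

\begin{proof}
The manifold $M$ is simply connected. The metric $g$ dominates the product metric and is therefore complete. It
is non-positively curved by \eqref{eq:sec}.
\end{proof}

\begin{lem}\label{jets}
All derivatives of $f_j$ of positive order vanish on $B \setminus U_j$.
\end{lem}

\begin{proof}
The set $B \setminus U_j = \{f_j \leq 1\}$ is closed and convex. Its interior is non-empty, since it contains
$U_i$ for $i \neq j$. It is therefore the closure of its interior, on which $f_j$ is constant.
\end{proof}

\subsection{Geodesics and flats}
The whole construction rests on the following observation.

\begin{lem}\label{twoends}
For each geodesic $c : \RR \to M$, the curve $c_0$ meets at most two of the sets $U_j$.
\end{lem}

\begin{proof}
The horizontal part of the geodesic equation reads
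$$\nabla_{c_0'} c_0' = \sum_{i=1}^m f_i\, g_i(c_i',c_i')\, \nabla f_i .$$
Set $h_j = f_j \circ c_0$. For $i \neq j$ the gradients $\nabla f_i$ and $\nabla f_j$ have disjoint supports.
Therefore
$$h_j'' = \Hess f_j(c_0',c_0') + f_j\, g_j(c_j',c_j')\, |\nabla f_j|^2 \geq 0 .$$
It follows that $\{h_j \leq 1\}$ is an interval, possibly empty. If $c_0(t) \in U_j$, this interval does not
contain $t$. Hence $c_0$ maps at least one of the half-lines $(-\infty,t]$ and $[t,+\infty)$ into $U_j$. Since
the sets $U_j$ are pairwise disjoint, at most one of them contains $c_0(s)$ for all large $s$, and at most one
contains $c_0(-s)$ for all large $s$.
\end{proof}

Given a two-element subset $J \subset \{1,\dots,m\}$, we let $M_J$ be the manifold
$B \times \prod_{j \in J} F_j$ with the metric $g_B + \sum_{j\in J} f_j^2 g_j$. As in Lemma~\ref{hadamard}, it is
a Hadamard manifold. We denote by $g^J$ the metric on $M$ obtained by viewing $M$ as the \emph{Riemannian
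product}
$$M_J \times \prod_{l \notin J} F_l ,$$
and by $A_J \subset M$ the set of points whose projection to $B$ lies outside $\bigcup_{l \notin J} U_l$.

By Lemma~\ref{jets}, the metrics $g$ and $g^J$ agree to infinite order at each point of $A_J$. In particular a
curve contained in $A_J$ is a geodesic for $g$ if and only if it is a geodesic for $g^J$. Along such a curve, the
two metrics have the same parallel transport and the same curvature tensor.

\begin{prop}\label{flats}
Every geodesic of $M$ is contained in an $(m-1)$-flat.
\end{prop}

\begin{proof}
Let $c$ be a geodesic. Unit vectors with a non-zero horizontal component are dense. By \S\ref{sec:flats}, we may
thus assume that $c_0$ is not constant.

Lemma~\ref{twoends} provides a pair $J$ such that $c$ is contained in $A_J$. Hence $c$ is a geodesic for the
product metric $g^J$. Its component $c_J$ in $M_J$ is a non-constant geodesic. For each $l \notin J$, the
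component $c_l$ is a geodesic of $F_l$, possibly constant, and we choose a geodesic line $L_l \subset F_l$
containing it. Then
$$E = c_J(\RR) \times \prod_{l \notin J} L_l$$
is an $(m-1)$-flat for $g^J$ which contains $c$.

The projection of $E$ to $B$ is $c_0(\RR)$, so that $E \subset A_J$. Therefore $g$ and $g^J$ induce the same
metric on $E$, and the straight lines of $E$ are geodesics for $g$. This means that $E$ is a flat for $g$.
\end{proof}

\begin{prop}\label{rank}
Assume that each $F_j$ contains a geodesic of rank one, and that some geodesic of rank one in $B$ meets both
$U_1$ and $U_2$. Then $M$ contains a geodesic along which the space of parallel Jacobi fields has dimension
$m-1$. In particular $M$ has rank exactly $m-1$.
\end{prop}

\begin{proof}
Let $c_0$ be the given geodesic of $B$ and set $J = \{1,2\}$. Slices of the form $B \times \{y\}$ are totally
geodesic. Hence $c_0$ lifts to a horizontal geodesic of $M$, and Lemma~\ref{twoends} shows that $c_0$ avoids
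$U_l$ for all $l \notin J$. It also lifts to a horizontal geodesic $c_J$ of $M_J$.

\smallskip\noindent
\emph{We claim that $c_J$ has rank one in $M_J$.}

\smallskip
Let $w$ be a parallel Jacobi field along $c_J$. The decomposition $TB \oplus TF_1 \oplus TF_2$ is parallel along
$c_J$, and by \eqref{eq:mixed} it is preserved by the operator $R(\cdot,c_J')c_J'$. Hence the components
$w_0,w_1,w_2$ of $w$ are parallel Jacobi fields. The first one is a multiple of $c_0'$, since $c_0$ has rank one.
For $j \in J$, formula \eqref{eq:mixed} gives $(f_j \circ c_0)''\, w_j = 0$. The function $f_j \circ c_0$ is
bounded below. It is not constant, because $c_0$ meets both $U_j$ and its complement. So its second derivative is
non-zero somewhere, and the parallel field $w_j$ vanishes. This proves the claim.

\smallskip
For each $l \notin J$, choose a geodesic $c_l$ of rank one in $F_l$. The curve $c = (c_J, (c_l)_{l \notin J})$ is
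a geodesic for $g^J$. In a Riemannian product, a field is a parallel Jacobi field if and only if each of its
components is. Thus the parallel Jacobi fields along $c$ are spanned by $c_J'$ and the $m-2$ fields $c_l'$. Since
$c$ lies in $A_J$, the same holds for the metric $g$. The last assertion now follows from
Proposition~\ref{flats}.
\end{proof}

\subsection{Holonomy}

\begin{prop}\label{holonomy}
Assume that $B$ has dimension $d \geq 2$ and holonomy group $\SO(d)$. Then $M$ has holonomy group $\SO(n)$, and
it is neither a Riemannian product nor a symmetric space.
\end{prop}

\begin{proof}
Fix a point $x = (b,y) \in M$, where $y \in \prod_j F_j$, and write
$$T_xM = V_0 \oplus V_1 \oplus \dots \oplus V_m$$
with $V_0$ tangent to $B$ and $V_j$ tangent to $F_j$. Let $\mathfrak h$ be the Lie algebra of the holonomy group
at $x$. Parallel transport inside the slice $B \times \{y\}$ preserves this decomposition. Along a loop in the
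slice, it acts on $V_0$ as it does in $B$, and trivially on the other summands. Hence
$\so(V_0) \subset \mathfrak h$.

Fix $j \geq 1$. The function $f_j$ is bounded below and not constant, so its Hessian does not vanish identically.
Choose $b' \in B$ and $Y \in T_{b'}B$ with $\nabla_Y \nabla f_j \neq 0$. The algebra $\mathfrak h$ contains the
parallel translates to $x$ of all curvature operators. We apply this to the operators $R(Y,X)$ at the point
$(b',y)$, with $X$ tangent to $F_j$, translated along a fixed curve in the slice. By \eqref{eq:mixed}, we obtain
a non-zero vector $u \in V_0$ such that
$$u \wedge X \in \mathfrak h \qquad \text{for all } X \in V_j .$$
For $A \in \so(V_0)$ we have $[A, u \wedge X] = Au \wedge X$. The vectors $Au$ fill the orthogonal complement of
$u$ in $V_0$. Therefore $\mathfrak h$ contains $Y \wedge X$ for all $Y \in V_0$ and $X \in V_j$.

Finally, given a unit vector $Y \in V_0$ and $X, X' \in V_1 \oplus \dots \oplus V_m$, we have
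$$[Y \wedge X, Y \wedge X'] = - X \wedge X' .$$
Hence $\mathfrak h = \so(T_xM)$. Since $M$ is simply connected, its holonomy group is $\SO(n)$.

This group acts irreducibly, so $M$ is not a product. If $M$ were symmetric, its curvature tensor would be
invariant under $\SO(n)$, and the curvature would be constant. It would then vanish, since $M$ contains a
$2$-flat by Proposition~\ref{flats}. This is incompatible with $\mathfrak h \neq 0$.
\end{proof}

\begin{rem}
The failure of the duality condition can be seen in Lemma~\ref{twoends}: a geodesic which enters the region above
$U_j$ never leaves it again. Notice also that $M$ is a product on a non-empty open subset. The holonomy group of
a simply connected analytic manifold is determined by any open subset, so the use of non-analytic functions is
essential here.
\end{rem}

\section{Flats of codimension one}

\begin{proof}[Proof of Theorem~\ref{corankone}]
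We may assume that the curvature tensor is non-zero at some point $p$. Let $\mathcal H$ be the set of hyperplanes
of $T_pM$ which are tangent to an $(n-1)$-flat through $p$. By assumption, their union is $T_pM$.

\smallskip\noindent
\emph{We claim that all members of $\mathcal H$ contain a common subspace $Z$ of dimension $n-2$.}

\smallskip
Fix $H \in \mathcal H$ and let $\nu$ be a unit normal vector. Since $H$ is tangent to a flat, we have
$R(x,y)z = 0$ for all $x,y,z \in H$. Consider the negative semi-definite quadratic form
$S(z) = \la R(\nu,z)z,\nu\ra$ on $H$. For all $a,z \in H$ we have
\begin{equation}\label{eq:S}
\la R(\nu+a,z)z, \nu+a\ra = S(z).
\end{equation}
Every plane not contained in $H$ is spanned by vectors of the form $\nu + a$ and $z$. As the curvature at $p$ is
non-zero, it follows that $S \neq 0$. Thus the zero set $Z$ of $S$ is a proper linear subspace of $H$.

Let $H' \in \mathcal H$ be different from $H$; such a hyperplane exists because $\nu \notin H$. It contains a
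vector of the form $\nu + a$, and all planes in $H'$ have zero curvature. By \eqref{eq:S}, the form $S$ vanishes
on $H \cap H'$. This intersection has dimension $n-2$, hence it coincides with $Z$. The claim follows.

\smallskip
Let $z \in Z$ be a unit vector and let $c$ be the geodesic tangent to $z$. Any point $q \in M$ lies on a geodesic
through $p$, and hence in an $(n-1)$-flat through $p$. By the claim, this flat contains $c$. Therefore $q$ lies
on a geodesic parallel to $c$. By \cite[II.2.14]{BH}, the manifold $M$ splits as a product in which $c$ is a
fibre. In particular $z$ extends to a parallel vector field on $M$. Since this holds for all unit vectors in $Z$,
the de~Rham decomposition theorem shows that $M$ splits off $\RR^{n-2}$.
\end{proof}

\section{Applications}

\subsection{Hyperbolic base}\label{sec:hyperbolic}
Let $d \geq 2$ and $m \geq 3$. Choose $m$ pairwise disjoint closed half-spaces in $B = \HH^d$. Let $\rho_j$ be
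the signed distance to the hyperplane bounding the $j$-th one, taken positive inside the half-space. Thus
$\Hess \rho_j = \tanh(\rho_j)\,(g_B - d\rho_j^2)$.

Let $\chi : \RR \to [0,1]$ be a smooth non-decreasing function which vanishes on $(-\infty,0]$, is positive on
$(0,\infty)$, and equals $1$ on $[1,\infty)$. For $\vareps > 0$ we set
$$\psi(t) = \int_0^t \chi(s)\, e^s\, ds
\qquad\text{and}\qquad
f_j = 1 + \vareps\, \psi \circ \rho_j .$$
Then
$$\Hess f_j = \vareps\, \psi''(\rho_j)\, d\rho_j^2
+ \vareps\, \psi'(\rho_j) \tanh(\rho_j)\,(g_B - d\rho_j^2) .$$
Both $\psi''$ and $\psi' \cdot \tanh$ are non-negative, so $f_j$ is convex. The set $U_j = \{f_j > 1\}$ is the
$j$-th open half-space. Hence the functions $f_j$ meet the requirements of \S\ref{sec:setup}.

For $t \geq 1$ we have $\psi'(t) = \psi''(t) = e^t$, and $\psi(t) - e^t$ is constant. It follows that there is a
constant $C = C(\vareps)$ with
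\begin{equation}\label{eq:bounds}
\frac{\|\Hess f_j\|}{f_j} \leq C
\qquad\text{and}\qquad
\frac1C \leq \frac{1+|\nabla f_j|^2}{f_j^2} \leq C .
\end{equation}

All geodesics of $\HH^d$ have rank one, and we may join a point of $U_1$ to a point of $U_2$. Moreover $\HH^d$
has holonomy group $\SO(d)$. Thus Propositions~\ref{rank} and~\ref{holonomy} apply whenever each $F_j$ is a line
or a real hyperbolic space.

\begin{proof}[Proof of Theorem~\ref{main}]
Take $m = k+1$, $d = n-k-1$, $\vareps = 1$ and $F_j = \RR$ for all $j$. Then $m \geq 3$, $d \geq 2$ and
$\dim M = n$. By Lemma~\ref{hadamard} and Propositions~\ref{rank} and~\ref{holonomy}, the manifold $M$ is a
Hadamard manifold of rank $k$ with holonomy group $\SO(n)$, and it is neither a product nor symmetric. Its
curvature is bounded by \eqref{eq:sec} and \eqref{eq:bounds}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ricci}]
Take $F_j = \HH^{e_j}$ and let $g_\vareps$ be the resulting metric. It depends smoothly on $\vareps$ and is the
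product metric for $\vareps = 0$. For $\vareps>0$, the assertions on the rank, the holonomy and the sectional
curvature follow as in the preceding proof.

Locally, $M$ is the Riemannian product of some $\HH^d \times_{f_j} \HH^{e_j}$ with hyperbolic spaces of dimension
at least two. On the latter, the Ricci curvature is at most $-1$. On the former, it is at most $-1$ in horizontal
directions and at most $-1/C$ in vertical directions, by \eqref{eq:ric} and \eqref{eq:bounds}, and the mixed
terms vanish.
\end{proof}

\subsection{Quotients of quadratic growth}

\begin{proof}[Proof of Theorem~\ref{growth}]
Set $m = n-2 \geq 3$. Start with a compact hyperbolic surface of genus zero with $m$ geodesic boundary circles.
In a thin collar of each of them, the metric reads $dr^2 + \cosh^2(r)\, d\tau^2$ with $0 \leq r \leq 2\delta$.
Replace $\cosh$ by a smooth positive convex function which is constant near $0$ and agrees with $\cosh$ for
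$r \geq \delta$. This is possible when $\delta$ is small. Then attach a flat half-cylinder
$[0,\infty) \times S^1$ to each boundary circle.

We obtain a complete surface $\Sigma$ of non-positive curvature with $m$ flat cylindrical ends. Every path
joining two distinct ends passes through the region of curvature $-1$.

Let $\varphi : [0,\infty) \to [1,\infty)$ be a smooth convex function which equals $1$ exactly on $[0,1]$ and is
affine on $[2,\infty)$. Define $f_j$ on $\Sigma$ by $f_j(s,\tau) = \varphi(s)$ on the $j$-th half-cylinder and
$f_j = 1$ elsewhere. This is a convex function. We set
$$N = \Sigma \times (\RR/\mathbf Z)^m,
\qquad g = g_\Sigma + \sum_{j=1}^m f_j^2\, dx_j^2 .$$
Assertion (i) is clear.

The universal cover of $N$ is the manifold $M$ of \S\ref{sec:setup}, where $B$ is the universal cover of $\Sigma$
and $F_j = \RR$. In particular $N$ is complete and non-positively curved. The surface $B$ is not flat, so its
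holonomy group is $\SO(2)$. A geodesic of $B$ joining $U_1$ to $U_2$ passes through a point of negative
curvature, and thus has rank one. Hence (iii) follows from Propositions~\ref{rank} and~\ref{holonomy}.

Over the $j$-th end, the metric of $N$ reads
$$ds^2 + \varphi(s)^2 dx_j^2 + (\text{a fixed flat metric on a torus of dimension } m).$$
It is flat for $s \geq 2$, where $\varphi$ is affine. The volume of its cross-section is proportional to
$\varphi(s)$, which grows linearly. Since every point of that cross-section is at distance $s+O(1)$ from a fixed
base point, the volume growth is quadratic.

Finally, $g$ dominates the product metric on $\Sigma \times (\RR/\mathbf Z)^m$, in which the lengths of
non-contractible loops are bounded away from zero. As the curvature is non-positive, this bounds the injectivity
radius of $N$ from below. This proves (ii).
\end{proof}

\subsection{The Tits boundary}

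\begin{proof}[Proof of Corollary~\ref{tits}]
Let $M$ be the manifold constructed in the proof of Theorem~\ref{main}, with $n = k+3$. The group $\RR^m$ acts
isometrically on $M$ by translations of the fibres. If $b \in B$ lies outside all the sets $U_j$, then all the
gradients $\nabla f_j$ vanish at $b$, so that $\{b\} \times \RR^m$ is a flat. Its subflat $\{b\} \times \RR^k$ is
periodic under $\mathbf Z^k$.

Two boundary points at Tits distance greater than $\pi$ are joined by a geodesic which bounds no flat half-plane,
and the endpoints of a geodesic which does bound one are at distance $\pi$; see \cite[II.9.21]{BH}. Since $M$ has
rank at least two, its Tits boundary $\partial M$ has diameter $\pi$. In particular it is connected.

If $\partial M$ were a non-trivial spherical join, then $M$ would be a product by \cite[II.9.24]{BH},
contradicting Proposition~\ref{holonomy}.

Suppose that $\partial M$ is a spherical building. Every spherical building is the join of a sphere and of thick
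irreducible buildings, some of which may be absent; see \cite[\S3.3 and \S3.7]{KL}. As $\partial M$ is connected
and not a join, it must be thick and irreducible. B.~Leeb's theorem \cite[Main Theorem]{Leeb} states that a
locally compact geodesically complete CAT(0) space whose Tits boundary is a connected thick irreducible building
is a symmetric space or a Euclidean building. The first case is excluded by Proposition~\ref{holonomy}. So is the
second, since geodesics of $M$ do not branch and $M$ is not flat.
\end{proof}

\begin{thebibliography}{BeSc18}

\bibitem[Bal85]{Ballmann} W.~Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. (2)
\textbf{122} (1985), 597--609.

\bibitem[BeSa02]{BerS} J.~Berndt and E.~Samiou, \emph{Rank rigidity, cones, and curvature-homogeneous Hadamard
manifolds}, Osaka J. Math. \textbf{39} (2002), 383--394.

\bibitem[BeSc18]{BetS} R.~G. Bettiol and B.~Schmidt, \emph{Three-manifolds with many flat planes}, Trans. Amer.
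Math. Soc. \textbf{370} (2018), 669--693.

\bibitem[BO69]{BO} R.~L. Bishop and B.~O'Neill, \emph{Manifolds of negative curvature}, Trans. Amer. Math. Soc.
\textbf{145} (1969), 1--49.

\bibitem[BH99]{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren
Math. Wiss. 319, Springer, 1999.

\bibitem[BuSp87]{BS} K.~Burns and R.~Spatzier, \emph{Manifolds of nonpositive curvature and their buildings},
Publ. Math. IH\'ES \textbf{65} (1987), 35--59.

\bibitem[CL10]{CL} P.-E. Caprace and A.~Lytchak, \emph{At infinity of finite-dimensional CAT(0) spaces}, Math.
Ann. \textbf{346} (2010), 1--21.

\bibitem[CM09]{CM} P.-E. Caprace and N.~Monod, \emph{Isometry groups of non-positively curved spaces: structure
theory}, J. Topol. \textbf{2} (2009), 661--700.

\bibitem[EH90]{EH} P.~Eberlein and J.~Heber, \emph{A differential geometric characterization of symmetric spaces
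of higher rank}, Publ. Math. IH\'ES \textbf{71} (1990), 33--44.

\bibitem[Gro78]{Gromov} M.~Gromov, \emph{Manifolds of negative curvature}, J. Differential Geom. \textbf{13}
(1978), 223--230.

\bibitem[Heb93]{Heber} J.~Heber, \emph{On the geometric rank of homogeneous spaces of nonpositive curvature},
Invent. Math. \textbf{112} (1993), 151--170.

\bibitem[KL97]{KL} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean
buildings}, Publ. Math. IH\'ES \textbf{86} (1997), 115--197.

\bibitem[Lee00]{Leeb} B.~Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings
of higher rank by their asymptotic geometry}, Bonner Math. Schriften 326, 2000.

\bibitem[ON83]{ON} B.~O'Neill, \emph{Semi-Riemannian geometry}, Academic Press, 1983.

\bibitem[SS90]{SS} R.~Spatzier and M.~Strake, \emph{Some examples of higher rank manifolds of nonnegative
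curvature}, Comment. Math. Helv. \textbf{65} (1990), 299--317.

\bibitem[Sta24]{StI} S.~Stadler, \emph{CAT(0) spaces of higher rank I}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[Sta22]{StII} S.~Stadler, \emph{CAT(0) spaces of higher rank II}, arXiv:2212.07092.

\end{thebibliography}

\end{document}
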